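# The parabolic Anderson model without smoothness, in every spectral dimension below four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global well-posedness of the renormalised parabolic Anderson model with spatial white noise on compact Dirichlet spaces of spectral dimension $d<4$, assuming only heat kernel estimates of De Giorgi–Nash type. This covers closed surfaces and three-manifolds with merely measurable metrics, Neumann problems on three-dimensional Lipschitz domains, fractals, and jump operators with measurable kernels. For $d\le2$ the usual Wick counterterm suffices. On the four-dimensional torus no deterministic counterterm gives the same conclusion.

## 1. Introduction

### Previous results

The parabolic Anderson model (PAM) is the equation $\partial_tu=-Lu+\xi u$, where $\xi$ is time-independent white noise. Dahlqvist, Diehl and Driver [1] solved it for short times and smooth data when $L$ is the Laplacian of a smooth closed surface. The strongest related results known to me are these.

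* Bailleul and Bernicot [2] treat dimension two for semigroups with Gaussian and gradient estimates. With Frey [3] they treat smooth three-dimensional geometries. Hairer and Singh [4] develop regularity structures on smooth manifolds. Weyl's law and heat kernel bounds on smooth surfaces are proved in [5, 6].
* Broux, Singh and Steele [7] reach the full subcritical regime for sufficiently differentiable variable coefficients, using space-dependent counterterms. Ferdinand, Mackowiak and Minguella [8] reach it for fractional Laplacians and the harmonic oscillator.
* Labbé [9] constructs the Anderson Hamiltonian on boxes in dimension at most three. Matsuda and van Zuijlen [10] treat bounded Euclidean domains, but their Neumann theorem excludes three-dimensional white noise. Gerencsér and Hairer [11] treat that case on a cube.
* On fractal spaces, [12] treats noise that is white in time, and [13] treats Wick-renormalised stochastic quantisation.

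To my knowledge, the singular PAM has not been constructed for merely measurable coefficients, even on a surface. The same is true for general three-dimensional Lipschitz domains with Neumann conditions, and for fractals with $2<d<4$. We treat all these cases together.

### Setting

Let $(X,\varrho)$ be an infinite compact metric space with a finite Borel measure $\mu$ of full support. Let $(\mathcal E,\mathcal F)$ be a regular symmetric Dirichlet form on real $L^2=L^2(\mu)$, with associated operator $L\ge0$ and $L1=0$. Write $\mathcal E(u)=\mathcal E(u,u)$ and $P_t=e^{-tL}$.

Let $\Gamma$ be the strongly local energy measure and $j$ the symmetric jump measure in the Beurling–Deny formula [14]. For positive continuous $\phi$ put
$$\mathcal E_\phi(u)=\int\phi^2\,d\Gamma(u)+\iint\phi(x)\phi(y)(u(x)-u(y))^2\,j(dx,dy),$$
normalised so that $\phi=1$ gives $\mathcal E$. Write $\|\cdot\|$ for the supremum norm, and let
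$$\mathcal W=\{\phi\in C(X):\|\phi-1\|\le1/2\}.$$
For $\phi\in\mathcal W$ we have $\frac14\mathcal E\le\mathcal E_\phi\le\frac94\mathcal E$. Let $A_\phi$ be the operator of $\mathcal E_\phi$ on $L^2(\mu)$, and $T^\phi_t=e^{-tA_\phi}$.

**Assumption (A).** There are $d\in(0,4)$, $\alpha\in(0,1]$ and $C_0$ such that, for all $\phi\in\mathcal W$, $0<t\le1$, $f\in L^\infty$ and $x,y\in X$:

* (A1) $\|T_t^\phi\|_{1\to\infty}\le C_0t^{-d/2}$;
* (A2) $|T^\phi_tf(x)-T^\phi_tf(y)|\le C_0t^{-1/2}\varrho(x,y)\|f\|$;
* (A3) $T_t^\phi[\varrho(x,\cdot)](x)\le C_0t^\alpha$.

In applications $\varrho$ is a small power of the usual distance, so (A2) only asks for some Hölder continuity. Indeed, suppose balls of radius $r$ have measure comparable to $r^{d_h}$, and that, uniformly in $\phi$,
$$T^\phi_t(x,y)\le \frac{Ct^{-d_h/d_w}}{(1+t^{-1/d_w}\operatorname{dist}(x,y))^{d_h+d_w}},\qquad |T^\phi_tf(x)-T^\phi_tf(y)|\le Ct^{-N}\operatorname{dist}(x,y)^a\|f\|$$
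for some $a,N>0$. Then (A1)–(A3) hold with $d=2d_h/d_w$ and $\varrho=\operatorname{dist}^\varepsilon$ for small $\varepsilon$. For (A2), take a geometric mean with the trivial bound $2\|f\|$.

These estimates are known in the following classes. Each class is preserved, with uniform structural constants, by $\mathcal E\mapsto\mathcal E_\phi$.

1. $X$ is a closed manifold, or the closure of a bounded Lipschitz domain, of dimension $d\le3$. The form is $\int\langle a\nabla u,\nabla u\rangle$ on $H^1$, with $a$ symmetric, bounded, measurable and uniformly elliptic. The density of $\mu$ is bounded above and below [15, 16]. This includes every measurable Riemannian metric comparable to a smooth one.
2. $X$ is geodesic and Ahlfors regular, and $\mathcal E$ is strongly local with two-sided sub-Gaussian heat kernel bounds and $d_h<2d_w$. Stability of these bounds is proved in [17, 18]. Examples include all generalised Sierpiński carpets in $\mathbb R^n$, $n\le4$ [19].
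3. $X$ is an Ahlfors regular compact subset of Euclidean space, and $\mathcal E$ is a pure jump form with a measurable kernel comparable to $|x-y|^{-d_h-d_w}$, where $d_h/2<d_w<2$ [20].

Fix an orthonormal basis $(e_k)$ of $L^2$. White noise is the formal series $\xi=\sum g_ke_k$, where the $g_k$ are the coordinates on $\mathbb R^{\mathbb N}$ with the standard Gaussian measure. If $S$ is Hilbert–Schmidt, then $S\xi=\sum g_kSe_k\in L^2$ almost surely.

Fix $K\ge1$. A *regularisation* is a sequence $\xi_n=S_n\xi$, where the $S_n$ are Hilbert–Schmidt, $\|S_n\|_{2\to2}\le K$, and $S_n,S_n^*\to I$ strongly. Examples are $S_n=P_{1/n}$ and spectral projections.

### Results

**Theorem A.** Assume (A). There are a deterministic map $S\mapsto c(S)\in L^2$ and a random self-adjoint operator $H$, with compact resolvent and continuous heat kernel $k_t(x,y)$, with the following properties.

1. For every regularisation, $H_n=L-\xi_n+c(S_n)$ converges to $H$ in probability, in the norm-resolvent sense. The heat kernels converge in probability, uniformly on $[\tau,T]\times X^2$ for all $0<\tau<T<\infty$. Thus the solutions of
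$$\partial_tu_n=-Lu_n+(\xi_n-c(S_n))u_n,\qquad u_n(0)=u_0,$$
converge in probability, uniformly on $[\tau,T]\times X$, for every finite measure $u_0$. If $u_0\in C(X)$, one may take $\tau=0$.
2. Almost surely, $H(\xi+h)=H(\xi)-h$ for all $h\in L^2$.
3. There is a random variable $M$ with $\mathbb P(M>s)\le C\exp(-s^{2-d/2}/C)$ such that $H\ge-M$ and $0\le k_t\le Ct^{-d/2}e^{2Mt}$ for all $t>0$.
4. Almost surely, the ordered eigenvalues satisfy $\ell_k(H)/\ell_k(L)\to1$.
5. The function $c(S)$ is invariant under every measure-preserving homeomorphism whose action commutes with $L$ and $SS^*$. In particular, it is constant in translation-invariant situations.

**Theorem B.** If $d\le2$, assertions 1–4 also hold with the explicit Wick counterterm
$$w_n(x)=\mathbb E\big[\xi_n(x)\,((L+1)^{-1}\xi_n)(x)\big]$$
in place of $c(S_n)$. The limit is $H-b$, where $b\in L^2$ is deterministic and independent of the regularisation.

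This is the time-independent form of the renormalisation in [1]. Theorem B therefore extends the well-posedness result of [1] to measurable metrics, all times and measure-valued data.

**Theorem C.** Let $L=-\Delta$ on $\mathbb T^4$, and let $\xi_n$ be the projection of $\xi$ onto the eigenvalues at most $n$. There are no deterministic $c_n\in L^2$ for which the time-one heat kernels of the form sums $L-\xi_n+c_n$ converge uniformly, in probability, to an almost surely nonzero limit.

For $d>2$ our counterterm is defined implicitly, by condition (9) below, and I do not claim that it is a local function of the coefficients. The limit $H$ depends on the choice of this normalisation, but not on the regularisation.

### Method

We describe a potential $V$ by the single function $\phi=\lambda(L-V+\lambda)^{-1}1$. When $\phi$ is uniformly close to $1$, a ground-state transform controls $L-V$, however large $V$ is. In this region $\phi$ depends weakly on the noise, so it concentrates, and the counterterm is chosen to centre it. This gives convergence with positive probability. Cameron–Martin shifts then give probability one. No perturbative expansion is used.

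Exponential transforms for the PAM appear in [21, 10]. Controlling fluctuations by a Gaussian Poincaré inequality, with counterterms fixing the means, is an idea from [22]; here it is applied to the solution itself. The role of shift covariance is inspired by [23], and the use of Gaussian isoperimetry by [24]. Standard Gaussian facts can be found in [25].

## 2. Resolvent estimates

Put $\theta=1-d/4>0$ and $G_z^\phi=(A_\phi+z)^{-1}$. Constants $C$ depend only on the space, the constants in (A), and $K$.

The algebra $\mathcal C=\mathcal F\cap C(X)$ is a form core. For $g,v\in\mathcal C$ with $g>0$,
$$\mathcal E_\phi(gv)-\mathcal E_\phi(g,gv^2)=\mathcal E_{\phi g}(v)\ge0.\tag{1}$$
This is the Leibniz rule for the local part, and direct expansion for the jump part.

Let $[f]_r=\sup_{\varrho(x,y)\le r}|f(x)-f(y)|$. For a bounded operator $T:L^2\to C(X)$ define
$$\|T\|_\gamma=\sup_S\mathbb E\|TS\xi\|,\qquad\|T\|_{\gamma,r}=\sup_S\mathbb E[TS\xi]_r,$$
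where $S$ ranges over Hilbert–Schmidt contractions. Composing on the right with $B$ increases either quantity by at most the factor $\|B\|_{2\to2}$. Taking $S$ of rank one gives $\|Th\|\le2\|T\|_\gamma\|h\|_2$ and $[Th]_r\le2\|T\|_{\gamma,r}\|h\|_2$.

**Lemma 1.** For $\phi\in\mathcal W$ and $z\ge1$, the operator $G^\phi_z:L^2\to C(X)$ is compact, and
$$\|G_z^\phi\|_{2\to\infty}\le Cz^{-\theta},\qquad\|G^\phi_z\|_\gamma\le Cz^{-\theta/2},\qquad\|G^\phi_z\|_{\gamma,r}\le Cr^{\theta/2}.$$
If $B_k^*\to0$ strongly on $L^2$, then $\|G_z^\phi B_k\|_\gamma\to0$. Moreover, $\|u\|_4^2\le C(\mathcal E(u)+\|u\|_2^2)$ for $u\in\mathcal F$.

*Proof.* Drop the superscript $\phi$ and write $\bar t=\min(t,1)$. Interpolation gives $\|T_t\|_{p\to\infty}\le C\bar t^{-d/(2p)}$. By (A2) and Arzelà–Ascoli, $T_t:L^2\to C(X)$ is compact.

For a Hilbert–Schmidt contraction $S$, the Gaussian variable $T_tS\xi(x)$ has standard deviation at most $C\bar t^{-d/4}$. Choose $p\ge2$ with $d/p\le\theta$. Then
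$$\mathbb E\|T_{2t}S\xi\|\le C\bar t^{-d/(2p)}\,\mathbb E\|T_tS\xi\|_p\le C\bar t^{-1+\theta/2}.$$
Also, (A2) gives $[T_tf]_r\le Cr^{\theta/2}\bar t^{-\theta/4}\|f\|$, so $\|T_t\|_{\gamma,r}\le Cr^{\theta/2}\bar t^{-1+\theta/4}$. Integrating against $e^{-zt}dt$ proves compactness and the three bounds.

Since $T_t$ is compact, $\|T_{2t}B_k\|_\gamma\le\|T_t\|_\gamma\|T_tB_k\|_{2\to2}\to0$. Dominated convergence gives the claim about $B_k$.

Finally, $\|P_t\|_{2\to4}\le C\bar t^{-d/8}$ and $d<4$. Hence $(L+1)^{-1/2}=\pi^{-1/2}\int_0^\infty t^{-1/2}e^{-t}P_t\,dt$ is bounded from $L^2$ to $L^4$. ∎

**Lemma 2.** Let $\phi,\phi'\in\mathcal W$, $\delta=\|\phi-\phi'\|$ and $z\ge1$. Then
$$\|G_z^\phi-G_z^{\phi'}\|_{p\to p}\le C\delta z^{-1}\log(2z)\qquad(1\le p\le\infty),\tag{2}$$
$$\|G_z^\phi-G_z^{\phi'}\|_{2\to\infty}\le C\delta z^{-\theta}\log(2z),\qquad\|G_z^\phi-G_z^{\phi'}\|_\gamma\le C\delta z^{-\theta/2}\log(2z).\tag{3}$$

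*Proof.* Write $G,G'$ for the two resolvents. By symmetry of the operators and interpolation, it suffices to prove (2) for $p=\infty$. Assume $\delta>0$ and $\|f\|\le1$, and put $u=zG_zf$ and $u'=zG'_zf$. Both lie in $\mathcal C$, and $\|u\|\le1$, $\|A_\phi u\|\le2z$.

Consider the measure
$$\nu(dx)=\phi(x)^2\Gamma(u)(dx)+\int_{y\in X}\phi(x)\phi(y)(u(x)-u(y))^2j(dx,dy).$$
Its mass is $\mathcal E_\phi(u)\le Cz$, and $2\int\zeta\,d\nu=2\mathcal E_\phi(u,u\zeta)-\mathcal E_\phi(u^2,\zeta)$ for $\zeta\in\mathcal C$.

*Step 1.* We claim that, for $Z\ge z$ and $\psi\in\mathcal C$,
$$\int\psi^2d\nu\le C\min(1,z^{1/2}Z^{-\alpha})\,\mathcal E(\psi)+CZ\|\psi\|_2^2.\tag{4}$$
Let $w=ZG_Z(u^2)-u^2$, so $\|w\|\le1$. By (A2), $u^2$ is $Cz^{1/2}$-Lipschitz. Hence (A3) gives $\|w\|\le a:=C\min(1,z^{1/2}Z^{-\alpha})$. Since $A_\phi(w+u^2)=-Zw$,
$$2\int\zeta\,d\nu=\mathcal E_\phi(w,\zeta)+\langle2uA_\phi u+Zw,\zeta\rangle.$$
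Take $g=w+2a$, which has values in $[a,3a]$, and $\zeta=\psi^2/g$. By (1), $\mathcal E_\phi(w,\zeta)=\mathcal E_\phi(g,\psi^2/g)\le\mathcal E_\phi(\psi)$. Thus
$$\frac2{3a}\int\psi^2d\nu\le\mathcal E_\phi(\psi)+\frac{5Z}a\|\psi\|_2^2,$$
which proves (4).

*Step 2.* We use Stampacchia's level-set method. For $k\ge0$ put
$$v=(u-u')/\delta,\qquad v_k=(v-k)_+,\qquad e(k)=\mathcal E(v_k)+z\|v_k\|_2^2.$$
The function $e$ is nonincreasing. Subtracting the equations for $u$ and $u'$ gives
$$\tfrac14e(k)\le\mathcal E_{\phi'}(v,v_k)+z\langle v,v_k\rangle=\delta^{-1}(\mathcal E_{\phi'}-\mathcal E_\phi)(u,v_k)\le C\nu(v\ge k)^{1/2}e(k)^{1/2}.$$
The last step is Cauchy–Schwarz: $\Gamma(v_k)$ is carried by $\{v\ge k\}$, and a jump contributes only if one of its endpoints lies there. So $e(k)\le C\nu(v\ge k)$, and in particular $e(0)\le Cz$.

For $s>0$ let $\psi=\min(1,v_{k+s}/s)$ and $y=e(k)/s^2$. Then $e(k+2s)\le C\int\psi^2d\nu$. Since $\psi$ is a normal contraction of $v_k/s$, we have $\mathcal E(\psi)+z\|\psi\|_2^2\le y$. Since $\psi^2\le(v_k/s)^4$, Lemma 1 also gives $\|\psi\|_2^2\le Cy^2$.

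Apply (4) with $Z=z$, and also with $Z=zy^{-1/2}$ when $0<y\le1$. We obtain
$$e(k+2s)\le Cy\qquad\text{and}\qquad e(k+2s)\le Cz\,y^{1+\kappa},\quad\kappa=\alpha/2.$$
(For $y>1$ the second bound follows from the first.) The first bound, with $s$ a large constant, gives $e(k)\le Cz\exp(-k/C)$.

By the second bound, $x_i=e(k_0+1-2^{-i})$ satisfies $x_{i+1}\le Cz16^ix_i^{1+\kappa}$. By induction, $x_i\le16^{-i/\kappa}x_0$ provided $x_0\le(Cz)^{-1/\kappa}16^{-1/\kappa^2}$. This condition holds for some $k_0\le C\log(2z)$. Then $e(k_0+1)=0$, so $v\le C\log(2z)$. Replacing $f$ by $-f$ proves (2).

*Step 3.* Since $G_z=\int_z^\infty G_s^2ds$,
$$G_z-G_z'=\int_z^\infty\big[(G_s-G'_s)G_s+G'_s(G_s-G'_s)\big]ds.$$
Use (2) with $p=\infty$ in the first term and $p=2$ in the second. Lemma 1 then gives (3). ∎

## 3. Ground-state coordinates

Let $\lambda\ge1$. In Sections 3 and 4, constants $C$ do not depend on $\lambda$. For $\phi\in\mathcal W$ define the self-adjoint operator
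$$H_\phi=\phi^{-1}A_\phi\phi^{-1}+\lambda(\phi^{-1}-1),\qquad D(H_\phi)=\phi D(A_\phi).$$
Here and below, functions also denote multiplication operators.

For $z\ge\lambda$ we have $H_\phi+z=\phi^{-1}(A_\phi+q)\phi^{-1}$, where $q=\lambda\phi+(z-\lambda)\phi^2$ takes values in $[z/4,9z/4]$. Therefore
$$R^\phi_z:=(H_\phi+z)^{-1}=\phi\,G^\phi_{2z}B,\qquad B=\big(1+(q-2z)G^\phi_{2z}\big)^{-1}\phi.\tag{5}$$
Since $\|(q-2z)G_{2z}^\phi\|_{2\to2}\le7/8$, we have $\|B\|_{2\to2}\le12$. By (2), $B$ is a $C\log(2z)$-Lipschitz function of $\phi$. Lemmas 1 and 2 now give
$$\|R_z^\phi\|_{2\to\infty}\le Cz^{-\theta},\qquad\|R^\phi_z-R_z^{\phi'}\|_{2\to\infty}\le Cz^{-\theta}\log(2z)\|\phi-\phi'\|.\tag{6}$$
Put $R_\phi=R^\phi_\lambda$ and $\beta=C\lambda^{-\theta/2}\log(2\lambda)$. Similarly, for $\|\cdot\|_*$ equal to either $\|\cdot\|_\gamma$ or $\|\cdot\|_{2\to\infty}$,
$$\|R_\phi\|_*\le\beta,\qquad\|R_\phi-R_{\phi'}\|_*\le\beta\|\phi-\phi'\|.\tag{7}$$
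We fix $\lambda$ so large that $\beta$ satisfies the finitely many smallness conditions of Section 4.

By Lemma 1, every $V\in L^2$ is infinitesimally $L$-bounded. So $L-V$ is self-adjoint on $D(L)\subset\mathcal C$, with form domain $\mathcal F$.

Suppose $\phi\in D(L)\cap\mathcal W$ and $V=\phi^{-1}(L+\lambda)(\phi-1)$. Then $L-V=H_\phi$. Indeed, (1) gives
$$\mathcal E(\phi v)-\int V\phi^2v^2d\mu=\mathcal E_\phi(v)+\lambda\int(\phi-\phi^2)v^2d\mu\qquad(v\in\mathcal C),$$
and $\phi\mathcal C=\mathcal C$ is a form core for both operators.

Let $U\subset L^2$ be the set of potentials obtained in this way with $\|\phi-1\|<1/2$. For $V\in U$, the function $\phi$ is unique and equals $\phi_V=\lambda(L-V+\lambda)^{-1}1$. Write $R_V=R_{\phi_V}=(L-V+\lambda)^{-1}$.

Let $V\in U$, $h\in L^2$, and let $\tilde\phi$ be continuous with $\|\tilde\phi-1\|<1/2$. Applying $R_V$ to the equation $(L-V-h+\lambda)\tilde\phi=\lambda$ shows that
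$$V+h\in U\ \text{ and }\ \phi_{V+h}=\tilde\phi\quad\Longleftrightarrow\quad(1-R_Vh)\tilde\phi=\phi_V.\tag{8}$$
Now $\|R_Vh\|_{\infty\to\infty}\le\beta\|h\|_2$. By a Neumann series, $U$ is open, and $V\mapsto\phi_V$ is smooth with derivative $h\mapsto R_V(\phi_Vh)$. Moreover, if $\|\phi_V-1\|\le1/4$, then $U$ contains the ball of radius $1/(10\beta)$ about $V$.

Define
$$\chi(V)=\min\{1,(2-8\|\phi_V-1\|)_+\}^2\quad\text{on }U,\qquad\chi=0\quad\text{off }U.$$
Thus $\chi=1$ when $\|\phi_V-1\|\le1/8$, and $\chi=0$ when $\|\phi_V-1\|\ge1/4$. Set $\phi_V=1$ off $U$, and put
$$F(V)=\chi(V)(\phi_V-1),\qquad\Phi=(\chi,F):L^2\to\mathbb R\times C(X),$$
with the sum norm on the target. The closed support of $\chi$ lies in $U$. Hence $\Phi$ and $\sqrt\chi$ are bounded and $C\beta$-Lipschitz on all of $L^2$.

**Lemma 3.** Let $V,V'\in U$ and $h\in L^2$. Put $\delta=\|\phi_V-\phi_{V'}\|$ and $a=1+2\beta\|h\|_2$. Then
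$$\|\Phi(V+h)-\Phi(V'+h)\|\le Ca^2\delta.$$
If $V+h$ and $V'+h$ both lie in $U$, then $\|\phi_{V+h}-\phi_{V'+h}\|\le a^2\delta$.

*Proof.* Suppose $V+h\in U$. Consider $Q=1-R_Vh$ and $Q'=1-R_{V'}h$ on $C(X)$. By the resolvent identity, $Q^{-1}=1+R_{V+h}h$, which has norm at most $a$. By (7), $Q-Q'$ has norm at most $\beta\|h\|_2\delta$. If $Q'\tilde\phi=\phi_{V'}$ and $\|\tilde\phi\|\le2$, then
$$\|\tilde\phi-\phi_{V+h}\|=\big\|Q^{-1}[\phi_{V'}-\phi_V+(Q-Q')\tilde\phi]\big\|\le a^2\delta.$$
With (8), this proves the second assertion.

For the first, symmetry and boundedness of $\Phi$ allow us to assume $\chi(V+h)>0$ and $a^2\delta\le1/5$. Then $Q^{-1}(Q-Q')$ has norm at most $1/10$. So $\tilde\phi=Q'^{-1}\phi_{V'}$ exists, and $\|\tilde\phi\|\le\frac{10}9(\frac54+\frac15)<2$. The last display gives $\|\tilde\phi-1\|\le\frac14+\frac15<\frac12$. By (8), $V'+h\in U$. The claim now follows from the second assertion, because on $U$ the map $\Phi$ is a Lipschitz function of $\phi_V$. ∎

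## 4. The counterterm

Let $\eta=S\xi$, where $S$ is Hilbert–Schmidt and $\|S\|_{2\to2}\le K$. Let $\tilde\eta$ be an independent copy.

We use the following form of the Maurey–Pisier inequality [26]. Let $Y$ be a Lipschitz map from $L^2$ to a separable Banach space, and let $N$ be a continuous seminorm on that space. Suppose that
$$\limsup_{s\to0}|s|^{-1}N(Y(y+sh)-Y(y))\le a(y,h)$$
for a Borel function $a$. Then
$$\mathbb EN\big(Y(\eta)-\mathbb EY(\eta)\big)\le\mathbb EN\big(Y(\eta)-Y(\tilde\eta)\big)\le\tfrac\pi2\,\mathbb E\,a(\eta,\tilde\eta).\tag{P}$$
The first step is Jensen's inequality. For the second, integrate along $\eta_t=\eta\cos t+\tilde\eta\sin t$, $0\le t\le\pi/2$, and use that $(\eta_t,\dot\eta_t)$ has the law of $(\eta,\tilde\eta)$.

For the map $\Phi$ one can take $a(V,h)=C1_U(V)\|R_V(\phi_Vh)\|$. By (7), for every $c\in L^2$,
$$\mathbb E\|\Phi(\eta-c)-\mathbb E\Phi(\eta-c)\|\le C\beta.$$

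Call $c\in L^2$ *admissible for $\eta$* if $\mathbb E\chi(\eta-c)\ge1/2$ and $\|\mathbb EF(\eta-c)\|\le1/64$. Our normalisation is the stronger condition
$$\mathbb E\chi(\eta-c)\ge\tfrac12,\qquad\mathbb EF(\eta-c)=0.\tag{9}$$
If $c$ is admissible, Markov's inequality shows that $\chi\ge1/4$ and $\|F\|\le1/32$ at $\eta-c$, outside an event of probability $C\beta$. These two bounds force $\|\phi_{\eta-c}-1\|\le1/8$. Thus, for small $\beta$, every admissible $c$ satisfies
$$\mathbb P(\chi(\eta-c)<1)\le C\beta\le\tfrac14.\tag{10}$$

**Proposition 4 (existence).** There is $c\in L^2$ satisfying (9).

*Proof.* For $(s,c)\in[0,1]\times L^2$ put $V=s\eta-c$ and
$$\mathcal T(s,c)=\frac{\mathbb E[s\eta\,\chi(V)\phi_V]}{\max\{\mathbb E[\chi(V)\phi_V],1/4\}}\in L^2.$$
This map is continuous and bounded.

It is also compact on bounded sets. Indeed, $F(V)=(L+\lambda)^{-1}(\chi(V)V\phi_V)$. Suppose $c$ stays in a bounded set and $\eta$ in a compact set. By Lemma 1, $\chi(V)\phi_V$ then stays in a compact subset of $C(X)$, and $\eta\chi(V)\phi_V$ in a compact subset of $L^2$. The law of $\eta$ is tight, $\|\eta\|_2$ is integrable, and closed convex hulls of compact sets are compact. So both expectations range over relatively compact sets.

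Since $\mathcal T(0,\cdot)=0$, the Leray–Schauder continuation theorem [27] gives a connected set of solutions of $c=\mathcal T(s,c)$ that contains $(0,0)$ and meets $\{s=1\}$.

Consider a solution with $\mathbb E\chi(V)\ge1/2$. There $\mathbb E[\chi(V)\phi_V]\ge1/4$, so the fixed-point equation says $\mathbb E[\chi(V)V\phi_V]=0$. Hence $\mathbb EF(V)=0$, and (10) gives $\mathbb E\chi(V)\ge3/4$.

On the connected set, the continuous function $\mathbb E\chi(V)$ therefore omits $[1/2,3/4)$. It equals $1$ at $(0,0)$, so it is at least $3/4$ throughout. A point with $s=1$ gives (9). ∎

**Proposition 5 (stability).** If $c,c'$ are admissible for the same $\eta$, then
$$\mathbb E\|\Phi(\eta-c)-\Phi(\eta-c')\|\le C\|\mathbb EF(\eta-c)-\mathbb EF(\eta-c')\|.$$
Moreover, the solution of (9) is unique.

*Proof.* Assume $c\ne c'$. Let $O=\{y\in L^2:y-c,\ y-c'\in U\}$, which is nonempty by (10). On $O$ put $\delta(y)=\|\phi_{y-c}-\phi_{y-c'}\|$. This is positive, because $\phi_V$ determines $V$.

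By Lemma 3, $\log\delta$ is $4\beta$-Lipschitz on $O$. Extend it to $L^2$, with the same constant, by
$$g(y)=\inf_{y_0\in O}\big(\log\delta(y_0)+4\beta\|y-y_0\|_2\big).$$
Lemma 3 also gives
$$\|\Phi(y-c)-\Phi(y-c')\|\le Ce^{g(y)}\qquad\text{for every }y\in L^2.\tag{11}$$
Let $D=\exp\mathbb Eg(\eta)>0$. Gaussian concentration gives $\mathbb Ee^{tg(\eta)}\le D^te^{8t^2\beta^2K^2}$ for real $t$. For small $\beta$ it follows that
$$\mathbb Ee^{2g(\eta)}\le2D^2,\qquad\mathbb Ee^{-g(\eta)}\le2/D.$$

Define the Lipschitz map
$$Y(y)=\chi(y-c)\chi(y-c')(\phi_{y-c}-\phi_{y-c'}).$$
It vanishes near every point outside $O$. At $y\in O$, write $\phi=\phi_{y-c}$ and $\phi'=\phi_{y-c'}$. In (P) we may take
$$a(y,h)=C\delta(y)\big(\|R_\phi(\phi h)\|+\|R_{\phi'}(\phi'h)\|\big)+\|R_\phi(\phi h)-R_{\phi'}(\phi'h)\|.$$
By (7), $\mathbb E\,a(y,\tilde\eta)\le C\beta e^{g(y)}$. Hence
$$\mathbb E\|Y(\eta)\|\le\|\mathbb EY(\eta)\|+C\beta D.$$

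Let $E$ be the event that $\chi(\eta-c)=\chi(\eta-c')=1$. By (10), $\mathbb P(E^c)\le C\beta$ and $\mathbb P(E)\ge1/2$. On $E$ we have $Y(\eta)=F(\eta-c)-F(\eta-c')$. Everywhere, both sides have norm at most $Ce^{g(\eta)}$. Two applications of Cauchy–Schwarz give
$$\|\mathbb EY(\eta)\|\le\|\mathbb EF(\eta-c)-\mathbb EF(\eta-c')\|+C\sqrt\beta\,D,$$
$$\mathbb E\|Y(\eta)\|\ge\mathbb E[1_Ee^{g(\eta)}]\ge\frac{\mathbb P(E)^2}{\mathbb Ee^{-g(\eta)}}\ge\frac D8.$$
For small $\beta$ we conclude that $0<D\le16\|\mathbb EF(\eta-c)-\mathbb EF(\eta-c')\|$. This proves uniqueness, and (11) gives the estimate. ∎

Let $c(S)$ be the solution of (9). It depends on $S$ only through the covariance $SS^*$. Its uniqueness implies assertion 5 of Theorem A.

**Proposition 6 (tightness).** If $V=S\xi-c(S)$, then $\mathbb E[\phi_V]_r\le Cr^{\theta/2}$ for all $r>0$.

*Proof.* Put $\varepsilon=r^{\theta/2}$. For $y\in U$ let $\tilde R_y=\phi_y^{-1}R_y$. By (5) and Lemma 1, $\|\tilde R_y\|_{\gamma,r}\le C\varepsilon$.

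If $y,y+h\in U$, then (8) gives $\phi_{y+h}/\phi_y=1+\tilde R_y(h\phi_{y+h})$. So
$$[\log\phi_{y+h}-\log\phi_y]_r\le C\varepsilon\|h\|_2.$$
Thus $y\mapsto[\log\phi_y]_r$ extends from $U$ to a nonnegative $C\varepsilon$-Lipschitz function $g$ on $L^2$. On $U$ we have $g(y)/2\le[\phi_y]_r\le2g(y)$. Let $m=\mathbb Eg(V)$. By (P), $\mathbb E|g(V)-m|\le C\varepsilon$. Therefore
$$\mathbb E[F(V)]_r\ge\tfrac12\mathbb E[\chi(V)g(V)]\ge m/4-C\varepsilon.$$

Now apply (P) to $F$ with the seminorm $[\cdot]_r$. Since $[f_1f_2]_r\le\|f_1\|[f_2]_r+\|f_2\|[f_1]_r$, we may take
$$a(y,h)=C1_U(y)\big([\tilde R_y(\phi_yh)]_r+g(y)\|R_y(\phi_yh)\|\big).$$
As $\mathbb EF(V)=0$, this gives $\mathbb E[F(V)]_r\le C\varepsilon+C\beta m$. For small $\beta$ we obtain $m\le C\varepsilon$. ∎

**Proposition 7 (convergence).** For every regularisation, put $V_n=\xi_n-c(S_n)$. Then $\Phi(V_n)$ converges in $L^1(\mathbb P;\mathbb R\times C(X))$. The limit $(\chi_\infty,F_\infty)$ does not depend on the regularisation, and $\mathbb E\chi_\infty\ge3/4$.

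*Proof.* We freeze the high modes of the noise and absorb them into the counterterm. Let $\Pi_N$ be the projection onto $e_1,\dots,e_N$, let $\Pi_N^\perp=I-\Pi_N$, and let $\tilde\xi$ be an independent white noise. Apply (P) conditionally on $\Pi_N\xi$:
$$\mathbb E\big\|\Phi(V_n)-\Phi\big(S_n\Pi_N\xi+S_n\Pi_N^\perp\tilde\xi-c(S_n)\big)\big\|\le C\,\mathbb E\,\epsilon_{n,N}(\phi_{V_n}),\tag{12}$$
where $\epsilon_{n,N}(\phi)=\|R_\phi\phi S_n\Pi_N^\perp\|_\gamma$.

As $n,N\to\infty$ jointly, $\Pi_N^\perp S_n^*\to0$ strongly. By (5) and Lemma 1, $\epsilon_{n,N}\to0$ pointwise on $\mathcal W$. By (7), these functions are uniformly bounded and uniformly Lipschitz, so they converge uniformly on compact sets. By Proposition 6 and Arzelà–Ascoli, the laws of $\phi_{V_n}$ are tight in $C(X)$. Hence the right side of (12) tends to zero as $n,N\to\infty$.

For fixed $N$ we also have $\mathbb E\|(S_n-I)\Pi_N\xi\|_2\to0$. Given $0<\varepsilon<1/64$, we can therefore fix $N$ so that, for all large $n$,
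$$\mathbb E\big\|\Phi(V_n)-\Phi\big(\Pi_N\xi+S_n\Pi_N^\perp\tilde\xi-c(S_n)\big)\big\|<\varepsilon.$$
By Fubini's theorem we may fix a value of $\tilde\xi$, depending on $n$, for which this bound still holds. This gives deterministic $\tilde c_n\in L^2$ with
$$\mathbb E\|\Phi(V_n)-\Phi(\Pi_N\xi-\tilde c_n)\|<\varepsilon.$$
By (9) and (10), all these $\tilde c_n$ are admissible for the same noise $\Pi_N\xi$, and $\|\mathbb EF(\Pi_N\xi-\tilde c_n)\|\le\varepsilon$. Proposition 5 now yields $\mathbb E\|\Phi(V_n)-\Phi(V_{n'})\|\le C\varepsilon$ for all large $n,n'$.

Interlacing two regularisations gives a regularisation, so their limits agree. The bound on $\mathbb E\chi_\infty$ follows from (10). ∎

## 5. Proof of Theorem A

From now on constants may depend on the fixed $\lambda$.

**Lemma 8.** Let $\phi\in\mathcal W$, $\|h\|_2\le\rho$ and $H=H_\phi-h$. Put $M=C(1+\rho^{1/\theta})$ with $C$ large.

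(a) $H$ is self-adjoint with compact resolvent, and $H\ge-M$. It has a continuous heat kernel with $0\le k_t\le Ct^{-d/2}e^{2Mt}$. Also $\ell_k(H)/\ell_k(L)\to1$.

(b) If $\phi_n\to\phi$ in $\mathcal W$ and $h_n\to h$ weakly in $L^2$, then $H_{\phi_n}-h_n\to H$ in all the senses of Theorem A(1).

*Proof.* *Resolvents.* By (6), we can choose $C$ so that $M\ge\lambda$ and $\rho\|R_z^\phi\|_{2\to\infty}\le1/8$ for $z\ge M$. By Kato–Rellich, $H$ is self-adjoint on $D(H_\phi)$, and
$$R:=(H+z)^{-1}=\sum_{i\ge0}R^\phi_z(hR_z^\phi)^i\qquad(z\ge M).$$
Thus $H\ge-M$, and $R:L^2\to C(X)$ is compact with norm at most $Cz^{-\theta}$.

In (b), enlarge $\rho$ to bound all $\|h_n\|_2$. Compactness of $R_z^\phi:L^2\to C(X)$, used for both factors, gives $\|R_z^\phi(h_n-h)R_z^\phi\|_{2\to\infty}\to0$. Together with (6), this shows that the series converge term by term. Hence the resolvents $R_n$ of $H_n=H_{\phi_n}-h_n$ satisfy $\|R_n-R\|_{2\to\infty}\to0$.

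*Kernels.* Take $z\ge2M$ and write $Rf(x)=\langle r_x,f\rangle$. By compactness, $x\mapsto r_x\in L^2$ is continuous. The heat kernel is
$$k_t(x,y)=\langle r_x,(H+z)^2e^{-tH}r_y\rangle.$$
Choosing $z=2M+1/t$ gives $|k_t|\le Cz^{2-2\theta}e^{Mt}\le Ct^{-d/2}e^{2Mt}$.

For fixed $z$, the middle operator is $f_t(R)$, where $f_t(s)=s^{-2}e^{tz-t/s}$ and $f_t(0)=0$. This function is jointly continuous for $t>0$ and $s\ge0$. So $k$ is continuous, and in (b) the kernels converge uniformly on $[\tau,T]\times X^2$. The form of $H$ does not increase under $u\mapsto|u|$, so $k_t\ge0$ by the Beurling–Deny criterion.

*Continuous data.* The function $g=\sum_{i\ge0}(R^\phi_Mh)^i\phi$ satisfies $1/4\le g\le7/4$ and $(H+M)g=(H_\phi+M)\phi>0$. By positivity, $e^{-tH}g\le e^{Mt}g$. Hence $\|e^{-tH}\|_{\infty\to\infty}\le7e^{Mt}$, and likewise for $H_n$.

For $f\in L^2$, the functions $e^{-tH_n}R_nf=R_ne^{-tH_n}f$ converge to $e^{-tH}Rf$ uniformly on $[0,T]\times X$. Also $\|R_nf-Rf\|\to0$. This proves convergence for data in $D(H)=\phi D(A_\phi)$. That space is dense in $C(X)$ by (A3), so convergence holds for all continuous data.

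*Eigenvalues.* Potentials in $L^2$ are infinitesimally bounded, hence infinitesimally form-bounded, relative to $L$ and to $H_\phi$. By min–max, adding one changes $\ell_k$ by a factor tending to $1$.

Let $\phi'=P_s\phi\in D(L)\cap\mathcal W$. Then $H_{\phi'}=L-V'$ with $V'\in L^2$, so $\ell_k(H_{\phi'})\sim\ell_k(L)$. The eigenvalues of $H_\phi+\lambda$ are the min–max values of
$$\frac{\mathcal E_\phi(v)+\lambda\int\phi v^2d\mu}{\int\phi^2v^2d\mu},\qquad v\in\mathcal F.$$
Replacing $\phi$ by $\phi'$ changes this quotient by a factor $1+O(\|\phi-\phi'\|)$. By (A3), this factor tends to $1$ as $s\to0$. Hence $\ell_k(H)\sim\ell_k(H_\phi)\sim\ell_k(L)$. ∎

*Proof of Theorem A.* Pass to a subsequence along which $\Phi(V_n)$ converges almost surely. On $\{\chi_\infty>0\}$, which has probability at least $3/4$, we have $V_n\in U$ for large $n$ and
$$\phi_{V_n}\to\phi_\infty:=1+F_\infty/\chi_\infty\quad\text{uniformly}.$$
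Choose a compact set $E\subset\mathbb R^{\mathbb N}$ with $\mathbb P(E)\ge1/2$ on which this holds and all the series $S_n\xi$ converge. Identify $L^2$ with $\ell^2\subset\mathbb R^{\mathbb N}$.

For $\xi_0\in E$ and $h\in L^2$, Lemma 8 gives
$$H_n(\xi_0+h)=H_{\phi_{V_n(\xi_0)}}-S_nh\ \longrightarrow\ H_{\phi_\infty(\xi_0)}-h,\tag{13}$$
where the equality holds for large $n$. Borell's isoperimetric inequality [25] gives
$$\mathbb P\big(E+\{h:\|h\|_2\le\rho\}\big)\ge1-e^{-\rho^2/2}.$$
So the subsequence converges on the shift-invariant set $E+L^2$, which has full measure. Call its limit $H$. Formula (13) proves assertion 2. Lemma 8 and Borell's inequality prove assertions 3 and 4, since $2\theta=2-d/2$.

Now take any subsequence of any regularisation. By Proposition 7, it has a further subsequence along which $\Phi(V_n)\to(\chi_\infty,F_\infty)$ almost surely. Interlace it with the subsequence chosen above and repeat the argument. The interlaced operators converge almost surely, so the new subsequence also has limit $H$. This proves assertion 1. Assertion 5 was proved in Section 4. ∎

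## 6. Proof of Theorem B

It suffices to show that $c(S_n)-w_n$ converges weakly in $L^2$. Its limit $b$ is then independent of the regularisation, by interlacing. Lemma 8(b) then applies in (13) with $S_nh+c(S_n)-w_n$ in place of $S_nh$.

Write $G_z=(L+z)^{-1}$, $Q_n=S_nS_n^*$, $\chi_n=\chi(V_n)$ and $\phi_n=\phi_{V_n}$. Note that $Q_n\to I$ strongly and $\theta\ge1/2$. Fix $f\in L^2$. The Hilbert–Schmidt norm of $fT$ is at most $\|f\|_2\|T\|_{2\to\infty}$. Hence the trace norm satisfies
$$\|fT_1T_2\|_{\rm tr}\le C\|f\|_2\|T_1\|_{2\to\infty}\|T_2\|_{2\to\infty}.\tag{14}$$
We have $\langle f,w_n\rangle=\operatorname{Tr}(fG_1Q_n)$. The operator $f(G_1-G_\lambda)=(\lambda-1)fG_1G_\lambda$ is trace class. So we may replace $G_1$ by $G_\lambda$ in the definition of $w_n$.

Condition (9) gives $\mathbb E[\chi_n\phi_n]=\mathbb E\chi_n$ and $\mathbb E[\chi_nV_n\phi_n]=0$. Thus $c(S_n)\mathbb E\chi_n=\mathbb E[\xi_n\chi_n\phi_n]$. Integrate by parts in each Gaussian coordinate. With $\mathcal D$ the Malliavin derivative, we obtain
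$$(\mathbb E\chi_n)\langle f,c(S_n)-w_n\rangle=\mathbb E\langle\mathcal D\chi_n,S_n^*(f\phi_n)\rangle+\mathbb E\big[\chi_n\operatorname{Tr}(fJ_\lambda^{\phi_n}Q_n)\big],\tag{15}$$
where $J^\phi_z=R_z^\phi\phi-\phi G_z$. Since $\mathbb E\chi_n\to\mathbb E\chi_\infty>0$, it remains to show that both terms on the right converge.

*First term.* Since $\sqrt\chi$ is Lipschitz, $\|\mathcal D\chi_n\|_2\le C\sqrt{\chi_n}$. Also $\chi_n\to\chi_\infty$ in $L^2(\mathbb P)$. As $\mathcal D$ is closed, $\mathcal D\chi_n$ converges weakly in $L^2(\mathbb P;L^2)$. On $\{\chi_\infty>0\}$, the factor $S_n^*(f\phi_n)$ converges strongly in that space. The contribution of $\{\chi_\infty=0\}$ is at most $C\|f\|_2\mathbb E[\sqrt{\chi_n}1_{\chi_\infty=0}]$, which tends to zero.

*Second term.* We have
$$J^\phi_\lambda=\int_\lambda^\infty\big((R^\phi_z)^2\phi-\phi G_z^2\big)dz=\int_\lambda^\infty\big(R_z^\phi J_z^\phi+J_z^\phi G_z\big)dz.$$
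So the second term equals $\int_\lambda^\infty I_n(z)\,dz$, where
$$I_n(z)=\mathbb E\big[\chi_n\operatorname{Tr}\big(f(R_z^{\phi_n}J_z^{\phi_n}+J_z^{\phi_n}G_z)Q_n\big)\big].$$
For fixed $z$, this converges by (6), (14) and Proposition 7. Moreover, $|I_n(z)|\le C\|f\|_2z^{-1/2}\mathbb E\|J_z^{\phi_n}\|_{2\to\infty}$. By dominated convergence, it is enough to prove
$$\mathbb E\|J_z^{\phi_n}\|_{2\to\infty}\le Cz^{-1/2-\varepsilon}\quad\text{for some }\varepsilon>0.\tag{16}$$

Let $\omega_\phi(t)=\sup_x\big(P_t[(\phi-\phi(x))^2](x)\big)^{1/2}\le1$. By (A3), $\omega_\phi(t)\le[\phi]_r+C(t^\alpha/r)^{1/2}$ for $t\le1$. Take $r=t^{\alpha/2}$. Proposition 6 gives
$$\mathbb E\,\omega_{\phi_n}(t)\le Ct^\kappa\qquad(t>0),\qquad\kappa=\alpha\theta/4.$$

Put $s=z^{-1/4}$ and $\phi'=P_s\phi$. Then $\|\phi-\phi'\|\le\omega_\phi(s)$, and $H_{\phi'}=L-V'$ with $\|V'\|_2\le C/s$. By the resolvent identity,
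$$J_z^\phi=(R_z^\phi-R_z^{\phi'})\phi+R_z^{\phi'}V'G_z\phi+(G_z\phi-\phi G_z).$$
By (6), the first two terms have $2\to\infty$ norms at most $Cz^{-1/2}\log(2z)\,\omega_\phi(s)$ and $Cz^{-3/4}$. For the third, Cauchy–Schwarz and (A1) give
$$\|P_t\phi-\phi P_t\|_{2\to\infty}\le C\omega_\phi(t)\min(t,1)^{-1/2}.$$
Integrating against $e^{-zt}dt$ bounds the expected norm of the third term by $Cz^{-1/2-\kappa}$. This proves (16). ∎

## 7. Proof of Theorem C

Give the torus volume one, and suppose such $c_n$ exist. Let $f_n(\xi)$ be the lowest eigenvalue of $H_n=L-\xi_n+c_n$. Let $\varphi_n$ be a normalised real ground state, and $\rho_n=\varphi_n^2$.

Since $e^{-f_n}=\|e^{-H_n}\|_{2\to2}$, the variables $f_n$ converge in probability to a finite limit. Also $\|\rho_n\|\le e^{f_n}\|e^{-H_n}\|_{1\to\infty}$, and the right side is bounded in probability.

Take a real Fourier basis $(e_i)$ with eigenvalues $\ell_i$. In dimension four, $\sum_{\ell_i>0}\ell_i^{-2}=\infty$. For each $m$, choose a finite shell $I=\{i:m\le\ell_i\le m'\}$ with $\sigma=\sum_I\ell_i^{-2}\ge m$. Put $a_i=1/(\sigma\ell_i)$, so that
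$$\sum_Ia_i/\ell_i=1,\qquad\sum_Ia_i^2\le1/m.$$
Let $\zeta=\sum_I\sqrt{a_i}\,\tilde g_ie_i$, with new independent standard Gaussians $\tilde g_i$, and let $Y=L^{-1}\zeta$.

The relative entropy of the law of $\xi+\zeta$ with respect to that of $\xi$ is at most $\sum a_i^2/4$. So their total variation distance tends to zero as $m\to\infty$.

Choose $n_0$ such that $\mathbb P(|f_n-f_{n_0}|>1/10)\le1/10$ for all $n\ge n_0$. If $m>n_0$, then $f_{n_0}(\xi+\zeta)=f_{n_0}(\xi)$. Hence, as $m\to\infty$ and uniformly in $n\ge n_0$,
$$\mathbb P\big(|f_n(\xi+\zeta)-f_n(\xi)|>1/5\big)\le1/5+o(1).\tag{17}$$

Now take $n\ge m'$, so that $H_n(\xi+\zeta)=H_n(\xi)-\zeta$. Use the trial function $\varphi_n(1+Y)$, and test the eigenvalue equation of $\varphi_n$ against $\varphi_n(1+Y)^2$. This gives
$$f_n(\xi+\zeta)-f_n(\xi)\le\frac{\int\rho_n(|\nabla Y|^2-2\zeta Y)-\int\rho_n\zeta(1+Y^2)}{\int\rho_n(1+Y)^2}.$$

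Condition on $\xi$. By stationarity, $\mathbb E|\nabla Y(x)|^2=\mathbb E[\zeta(x)Y(x)]=1$, so the first integral has mean $-1$. It is a quadratic form in $\zeta\in L^2$ of operator norm at most $C\|\rho_n\|$. Its variance is therefore at most $C\|\rho_n\|^2/m$.

The second integral is odd in $\zeta$, so it is nonnegative with probability at least $1/2$. The denominator tends to $1$ in probability, because $\mathbb EY(x)^2\le1/m$. Consequently
$$\mathbb P\big(f_n(\xi+\zeta)-f_n(\xi)\le-1/2\big)\ge1/2-o(1),$$
which contradicts (17). ∎
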